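\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\sS}{\mathsf S}
\newcommand{\en}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle_n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Grad}{Grad}
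\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\title[Phase diffusion on sparse graphs]{Phase diffusion for interacting oscillators\\ on sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic Kuramoto model on $d$-regular graphs with $n$ vertices. The degree $d\ge3$ is fixed, so there is no mean field limit. The graphs are locally tree-like expanders, for instance random regular graphs or Ramanujan graphs. For every degree and every coupling above the critical value of the tree, we prove that the synchronized equilibrium survives for exponentially long times and that, on the time scale $n$, its phase converges to a Brownian motion. The same limit holds from an arbitrary initial condition, provided the system is synchronized at some time much larger than $n^3$ and is observed from then on. The diffusion coefficient is given by a variational problem on the infinite tree, and it tends to the mean field value of Bertini, Giacomin and Poquet as $d\to\infty$. The main step is a decomposition of Varadhan type for invariant vector fields. We obtain it on a non-amenable graph and throughout the phase of broken symmetry.

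\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 60K35, 60F17, 82C20, 82C31.

\noindent\textit{Keywords and phrases:} Kuramoto model, sparse graphs, long time dynamics, phase diffusion, plane rotators, closed forms, Markov chains on trees.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Synchronization on sparse graphs}
Once a large population of noisy oscillators has synchronized, one wants to know how long the synchrony lasts and how the common phase moves in the meantime. On the complete graph, Bertini, Giacomin and Poquet \cite{BGP} proved that the phase performs a Brownian motion on times proportional to the size of the population. Coppini \cite{Cop} raised the question of the role of the network on long time scales. He proved that synchrony lasts for almost exponential times on graphs that are close, in cut norm, to the complete graph.

Both works linearize the McKean--Vlasov equation, which describes the system only when the degrees diverge. At fixed degree, neighboring oscillators remain correlated and the limit is an infinite system of diffusions on a tree \cite{LRW,ORS}. This approximation concerns bounded time intervals, on which the phase does not move.

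Here we treat both questions at fixed degree. The arguments are not perturbative: they cover cubic graphs, couplings arbitrarily close to the threshold, and arbitrarily strong couplings.

\subsection{The model}
Fix $d\ge3$ and $K>0$, and put $b=d-1$ and $\beta=2K/d$. Let $G_n$ be a simple $d$-regular graph on $\{1,\dots,n\}$ with edge set $E_n$, where $n$ runs through any sequence tending to infinity. The oscillators take values in $\T=\mathbb R/2\pi\Z$ and solve
\begin{equation}\label{eq:sde}
\dd\theta_i(t)=\frac Kd\sum_{j\sim i}\sin\big(\theta_j(t)-\theta_i(t)\big)\dd t+\dd W_i(t),
\end{equation}
where the $W_i$ are independent standard Brownian motions, independent of $\theta(0)$. We write $\bP_\nu$ for the law of the solution with initial law $\nu$. The dynamics is reversible for
\[
\pi_n(\dd\theta)\propto\exp\Big(\beta\sum_{ij\in E_n}\cos(\theta_i-\theta_j)\Big)\dd\theta .
\]
The degree of synchronization $r_n\ge0$ and the phase $\Psi_n$ are defined by
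\[
r_n(\theta)e^{i\Psi_n(\theta)}=\frac1n\sum_{j=1}^ne^{i\theta_j}.
\]

\subsection{The synchronized states on the tree}
Let $\cT$ be the $d$-regular tree, $o$ a root, $|x|$ the distance from $x$ to $o$, and $B_R=\{|x|\le R\}$. A \emph{subtree} is a nonempty finite connected set of vertices. Write
$\kappa(\alpha)=e^{\beta\cos\alpha}=\sum_jI_j(\beta)e^{ij\alpha}$, where the $I_j$ are the modified Bessel functions. The critical coupling $K_c=K_c(d)$ is the solution of
\[
(d-1)\,I_1(2K_c/d)=I_0(2K_c/d).
\]
For a positive function $m$ on $\T$, let $\sS m$ be the multiple of $\kappa*m^b$ with average one. Put $m_R=\sS^R(\kappa/I_0(\beta))$. The threshold in the next statement goes back to Pemantle and Steif \cite{PS}; a proof is included in Appendix A.

\begin{proposition}\label{p:m}
The functions $m_R$ converge uniformly to a smooth, positive and even solution $m$ of $\sS m=m$. It is nonconstant if and only if $K>K_c$, and then all its Fourier coefficients are positive.
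\end{proposition}

From now on $K>K_c$. The Gibbs measures in $B_R$ with boundary condition $0$ converge to a Gibbs measure $\mu$ on $\T^\cT$. Its marginal on a subtree $S$ has density proportional to
\[
\prod_{xy\text{ edge of }S}\kappa(\theta_x-\theta_y)\prod_{x\in S}m(\theta_x)^{d-\deg_S(x)} .
\]
Thus $\mu$ is a reversible Markov chain indexed by $\cT$, with one-site density $\rho\propto m^d$ and transition density $P(\alpha,\alpha')\propto\kappa(\alpha-\alpha')m(\alpha')^b/m(\alpha)$. It is invariant under the automorphisms of $\cT$ and under $\theta\mapsto-\theta$, and $r:=\mu(\cos\theta_o)>0$. Let $\mu^\psi$ be its image when all the angles are rotated by $\psi$. The manifold of synchronized states is
\[
M=\{\mu^\psi:\psi\in\T\}.
\]

\subsection{The graph's perspective}
We use two deterministic conditions.
\begin{itemize}
\item[(H1)] For every $R$, the ball of radius $R$ around $i$ in $G_n$ is a tree for all but $o(n)$ vertices $i$.
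\item[(H2)] There is $\gamma>0$ such that $\sum_{ij\in E_n}(v_i-v_j)^2\ge\gamma\sum_iv_i^2$ for all $n$ and all $v\in\mathbb R^n$ with $\sum_iv_i=0$.
\end{itemize}
Every sequence of connected $d$-regular Ramanujan graphs satisfies both; see \cite{AGV} for (H1). Uniform random $d$-regular graphs satisfy both in probability, by the usual count of short cycles and by \cite{Fri}. For them, our conclusions hold conditionally on the graph, in probability.

\subsection{Set-up and notations}
We write $\E$ for the expectation under $\mu$, $\E_A=\E[\,\cdot\,|\theta_A]$, and $\norm\cdot$ for $L^2$ norms. Relative entropy is denoted by $\Ent(\cdot|\cdot)$. Constants $C,c$ may depend on $d$ and $K$ and may change from line to line.

A function on $\T^\cT$ is \emph{local} if it depends on finitely many coordinates. It is \emph{symmetric} if it is smooth, local, and invariant under the automorphisms fixing $o$. A symmetric $f$ has a well-defined copy $f^x$ centered at each $x\in\cT$. It also has a copy $f^i$ centered at $i\in G_n$: fix $R$ such that $f$ depends on $\theta_{B_R}$, and set $f^i=0$ if the ball of radius $R+1$ around $i$ is not a tree. Put $\av f=\frac1n\sum_if^i$.

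Choose symmetric functions $f_1,f_2,\dots$, bounded by one, whose span is uniformly dense among symmetric functions, and define
\[
\dist_n(\theta,M)=\inf_{\psi\in\T}\sum_{l\ge1}2^{-l}\big|\av{f_l}(\theta)-\mu^\psi(f_l)\big| .
\]
Let $\hat\theta_i=\theta_i-\Psi_n(\theta)$. Under (H1), compactness of $\T$ shows that along any sequence of configurations
\begin{equation}\label{eq:lln}
\dist_n(\theta,M)\to0\quad\Longrightarrow\quad r_n(\theta)\to r\ \text{ and }\ \av f(\hat\theta)\to\mu(f)\ \text{ for all symmetric }f.
\end{equation}
In particular the empirical measure is then close to $\rho(\cdot-\Psi_n)$.

On $\cT$ or on $G_n$, the divergence of a vector field $U=(U_x)$ is
\[
\Div U=\sum_x(\partial_xU_x+h_xU_x),\qquad h_x=\beta\sum_{y\sim x}\sin(\theta_y-\theta_x).
\]
A \emph{local field} on $\cT$ has finitely many nonzero components, all smooth and local. It is \emph{symmetric} if it is equivariant under the automorphisms fixing $o$, and then it has copies $U^x$ and $U^i$ as above.

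Let $\cF$ be the Hilbert space of fields $F=(F_x)_{x\in\cT}$ that are equivariant under all automorphisms and have $F_o\in L^2(\mu)$, with scalar product $(F,F')=\E[F_oF_o']$. It contains the constant field $\one$, which generates the rotations. For symmetric $f$ and $U$, it also contains
\[
\Grad f=\Big(\sum_y\partial_xf^y\Big)_{x\in\cT},\qquad \bar U=\sum_yU^y .
\]
Let $\cG$ be the closure of the fields $\Grad f$, and $\cC$ the closure of the fields $\bar U$ with $\Div U=0$. Finally, define
\begin{equation}\label{eq:D}
D=D(d,K)=\inf\big\{\norm{\Grad f}^2:\ f\text{ symmetric},\ (\one,\Grad f)=1\big\}.
\end{equation}
The function $f=r^{-1}\sin\theta_o$ is admissible, so $D<\infty$.

\section{Main results}
Throughout this section $d\ge3$ and $K>K_c(d)$ are arbitrary.

\subsection{Long time behavior in the supercritical regime}

\begin{theorem}\label{t:stay}
Assume \textup{(H1)} and \textup{(H2)}. For every $\varepsilon>0$ there is $c>0$ such that, for large $n$,
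\[
\bP_{\pi_n}\Big(\sup_{t\le e^{cn}}\dist_n(\theta(t),M)>\varepsilon\Big)\le e^{-cn}.
\]
If $\Ent(\nu_n|\pi_n)=o(n)$, the $\bP_{\nu_n}$-probability of the same event tends to zero.
\end{theorem}

The entropy condition allows one to condition $\pi_n$ on any event of probability $e^{-o(n)}$, or to prepare the system in a vanishing external field.

\subsection{The motion of the phase}
The following is the main result of the paper.

\begin{theorem}\label{t:phase}
Assume \textup{(H1)}. Let $\nu_n$ be initial laws and let $t_n\ge0$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] \textup{(H2)} is satisfied and $\sup_n\Ent(\nu_n|\pi_n)<\infty$;
\item[(b)] $t_n/n^3\to\infty$ and $\dist_n(\theta(t_n),M)\to0$ in $\bP_{\nu_n}$-probability.
\end{itemize}
Then, for every $T>0$, $\sup_{t\le T}\dist_n(\theta(t_n+nt),M)\to0$ in probability, and the continuous lift of the phase satisfies
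\[
\Big(\Psi_n(\theta(t_n+nt))-\Psi_n(\theta(t_n))\Big)_{t\in[0,T]}\ \Longrightarrow\ \big(\sqrt D\,W(t)\big)_{t\in[0,T]}
\]
in $C([0,T])$. Here $W$ is a standard Brownian motion and $D$ is given by \eqref{eq:D}.
\end{theorem}

Case (a) includes the equilibrium dynamics with $t_n=0$. Case (b) puts no restriction on the initial condition, which may be deterministic and depend on the graph. By Theorem \ref{t:stay}, it applies whenever (H2) holds, $\Ent(\nu_n|\pi_n)=o(n)$ and $n^3\ll t_n\le e^{o(n)}$.

On an expander, times of order $n$ are far longer than the diameter. Nevertheless the limit depends on the graph only through its degree.

\begin{proposition}\label{p:D}
One has
\[
1-\frac{4\pi^2}{\int_\T\rho^{-1}}\ \le\ \frac1D\ \le\ 1-\E\Big[I_0\Big(\beta\Big|\sum_{y\sim o}e^{i\theta_y}\Big|\Big)^{-2}\Big].
\]
In particular $D>1$. If $K>1$ is fixed and $r_\infty>0$ solves $r_\infty=(I_1/I_0)(2Kr_\infty)$, then
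\[
\lim_{d\to\infty}D(d,K)=\big(1-I_0(2Kr_\infty)^{-2}\big)^{-1}.
\]
\end{proposition}

The limit is the variance found in \cite{BGP} for the complete graph. For comparison, the average of the lifted angles equals $\frac1n\sum_iW_i$ up to a constant, so it has variance one on this time scale. The excess $D-1$ is due to oscillators that make full turns relative to the population.

\begin{rem}
We do not prove that an arbitrary initial condition is attracted by $M$. We also do not treat irregular graphs, such as Erd\H os--R\'enyi graphs of bounded mean degree.
\end{rem}

\subsection{Vector fields on the tree}
Theorem \ref{t:phase} rests on a statement about $\mu$ alone.

\begin{theorem}\label{t:hodge}
The orthogonal decomposition $\cF=\cG\oplus\cC$ holds. Consequently
\[
1/D=\inf\big\{\norm{\one-\bar U}^2:\ U\text{ symmetric},\ \Div U=0\big\}.
\]
\end{theorem}

Local gradients bound the diffusivity of the phase on $G_n$ from above, and local divergence-free fields bound it from below. Theorem \ref{t:hodge} says that the two bounds meet. This is why no estimate on the mixing time of \eqref{eq:sde} is needed.

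\subsection{Organization of the paper}
After a discussion of earlier work and of the method, Section \ref{s:stay} proves Theorem \ref{t:stay}. Section \ref{s:phase} derives Theorem \ref{t:phase} from Theorem \ref{t:hodge} and proves Proposition \ref{p:D}. Section \ref{s:hodge} proves Theorem \ref{t:hodge}. Appendix A studies the equation $\sS m=m$, and Appendix B contains the mixing estimates for $\mu$.

\subsection{A glance at the existing literature}
The closest results are \cite{BGP} and \cite{Cop}. On the complete graph, the effect of natural frequencies on the phase is studied in \cite{LP}, propagation of chaos modulo rotations in \cite{DT}, and sharp exponential time scales in \cite{Ban}. We are not aware of an earlier limit theorem for the phase on sparse regular graphs.

For diffusions on sparse graphs, long time behavior is among the open directions in \cite{Ram}. Stationary states of the local equations are studied in \cite{LZ}, and the long time behavior of a Markovian version of these equations in \cite{HR}. These works concern the infinite system, in which the motion of the phase is not visible. For Ising and Potts dynamics on random regular graphs there are recent results on mixing within a phase \cite{GSS,LS,PaS}; there the symmetry is discrete.

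Our equilibrium analysis follows the scheme used for the Ising model in \cite{DM,MMS}, with the correlation inequalities of \cite{Gin,MMP}. Identifying the states of plane rotators from the equality case of such inequalities is an idea of \cite{BFL,MMP}.

Theorem \ref{t:hodge} is an analogue of Varadhan's decomposition of closed forms \cite{Var}; see also \cite{KL,BS}. The proofs on $\Z^N$ truncate a closed form to a large box and control the boundary terms through a spectral gap. On a tree, the boundary of a finite set is as large as the set itself, so we need a different argument.

\subsection{Outline of the proofs}
There are three steps.
\begin{enumerate}
\item A law with entropy $o(n)$ with respect to $\pi_n$ is locally Gibbs and has the largest possible edge correlation. This forces it to be close to $M$.
\item Following Kipnis and Varadhan \cite{KV}, we add a small corrector to $\Psi_n$. By Theorem \ref{t:hodge}, the gradient of the corrected phase is nearly divergence free. The line integral of a divergence-free field along the dynamics is a martingale.
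\item To prove Theorem \ref{t:hodge}, we expand the formal potential of a field orthogonal to $\cC$ into orthogonal terms $\Phi_S$ indexed by subtrees. Resampling the spins beyond a leaf of $S$ gives a contracting recursion, which shows that $\sum_{S:\,o\text{ leaf of }S}\norm{\Phi_S}^2<\infty$. We can then truncate the expansion according to the size of $S$, and no spatial boundary appears.
\end{enumerate}

\section{Long time dynamics close to $M$}\label{s:stay}

Let $\en(\beta)=\mu(\cos(\theta_x-\theta_y))$ for $x\sim y$. We shall use the entropy inequality
\begin{equation}\label{eq:ent}
\nu(A)\le\frac{\Ent(\nu|\pi)+\log2}{\log(1/\pi(A))}.
\end{equation}

\subsection{A characterization of $M$}

\begin{lemma}\label{l:rigid}
Every Gibbs measure $\nu$ on $\cT$ satisfies $\nu(\cos(\theta_x-\theta_y))\le\en(\beta)$ on each edge. If equality holds on all edges, $\nu$ is a mixture of elements of $M$. Moreover, $\mu$ has trivial tail.
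\end{lemma}

\begin{proof}
The inequality follows from Lemma \ref{l:gin}(ii), applied in $B_R$. If equality holds, it holds for almost every extremal component, so we may suppose that $\nu$ is extremal. Then $\nu$ is the limit of the Gibbs measures in $B_R$ with a fixed boundary configuration \cite[Theorem 7.12]{Geo}.

For $x\sim y$, consider in these finite systems the density of $\theta_y$ after the edge $xy$ has been erased. These densities are equicontinuous and bounded above and below. Along a subsequence they converge, for all $x\sim y$, to densities $w_{xy}$, which determine $\nu$. For the boundary condition $0$ the limit is $w\propto m^b$. By Lemma \ref{l:gin}(ii), the Fourier coefficients satisfy $|\hat w_{xy}(j)|\le\hat w(j)$.

Fix $x$, with neighbors $y_1,\dots,y_d$. For $J\in\mathbb R^d$ let
\[
Z(J)=\int\exp\Big(\sum_lJ_l\cos(\alpha-\alpha_l)\Big)\frac{\dd\alpha}{2\pi}\prod_lw_{xy_l}(\alpha_l)\dd\alpha_l,
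\]
and define $Z^+$ in the same way with $w$. Apply Lemma \ref{l:gin} to the two finite systems with the edges at $x$ erased. It shows that all the Taylor coefficients of the entire function $Z\partial_lZ^+-Z^+\partial_lZ$ are nonnegative. By assumption this function vanishes at $(\beta,\dots,\beta)$, so it vanishes identically. This holds for every $l$, hence $Z=Z^+$. At $J=(\beta,\dots,\beta)$ this reads
\[
\sum_{j_1+\dots+j_d=0}\ \prod_lI_{j_l}(\beta)\hat w(j_l)\,\Big(1-\prod_l\chi_l(j_l)\Big)=0,\qquad\chi_l=\hat w_{xy_l}/\hat w .
\]
The weights are positive, $|\chi_l|\le1$ and $\chi_l(0)=1$. Therefore $\prod_l\chi_l(j_l)=1$ whenever $\sum_lj_l=0$. As $d\ge3$, all the $\chi_l$ equal the same character of $\Z$. In other words $w_{xy_l}=w(\cdot-\psi_x)$ for some $\psi_x$. So $\theta_x$ and its neighbors all have density $\rho(\cdot-\psi_x)$. Since $r>0$, the angle $\psi_x$ does not depend on $x$, and $\nu\in M$.

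Applied to $\mu$, the argument shows that some element of $M$ is extremal. By rotation all of them are, and extremal Gibbs measures have trivial tail.
\end{proof}

\subsection{Concentration at equilibrium}

\begin{proposition}\label{p:ld}
Assume \textup{(H1)} and \textup{(H2)}. For every $\varepsilon>0$ there is $c>0$ such that $\pi_n(\dist_n(\cdot,M)>\varepsilon)\le e^{-cn}$ for large $n$.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, the laws $\nu_n=\pi_n(\,\cdot\,|\dist_n(\cdot,M)>\varepsilon)$ have $\Ent(\nu_n|\pi_n)=o(n)$. Along a further subsequence they have a local limit $\nu$. This is an automorphism-invariant law on $\T^\cT$ such that $\nu_n(\av f)\to\nu(f)$ for all symmetric $f$.

\emph{The limit is Gibbs.} Let $f$ be symmetric and let $g=f-\E_{B_R^c}f$. Split the vertices of $G_n$ into a bounded number of classes, so that vertices of the same class are far apart. Under $\pi_n$, given the spins outside the $R$-balls around the vertices of one class, the corresponding $g^i$ are independent and centered. By Hoeffding's inequality, $\pi_n(|\av g|>\eta)$ is exponentially small for each $\eta>0$. By \eqref{eq:ent}, $\nu(g)=0$. Averaging over automorphisms extends this to all smooth local $f$, which gives the DLR equations.

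\emph{The limit has maximal edge correlation.} Let $\mathcal E_n$ be the average of $\cos(\theta_i-\theta_j)$ over the edges. Let $|E_n|\phi_n(\beta,\lambda)$ be the logarithm of the partition function with an additional term $\lambda\sum_i\cos\theta_i$, $\lambda\ge0$. Take a supercritical $\beta'<\beta$. By convexity,
\[
\phi_n(\beta,0)-\phi_n(\beta',0)\ge(\beta-\beta')\,\partial_\beta\phi_n(\beta',\lambda)-C\lambda .
\]
The derivative is the mean of $\mathcal E_n$ at $(\beta',\lambda)$. By Lemma \ref{l:gin}(i), each edge correlation is at least its value in the $R$-neighborhood of the edge with free boundary. Let $n\to\infty$, then $R\to\infty$, then $\lambda\downarrow0$. By (H1) and Lemma \ref{l:cont},
\[
\liminf_n\big(\phi_n(\beta,0)-\phi_n(\beta',0)\big)\ge(\beta-\beta')\en(\beta').
\]
The exponential Chebyshev inequality now gives
\[
\pi_n\big(\mathcal E_n\le\en(\beta)-\eta\big)\le\exp\big(-|E_n|(\beta-\beta')(\eta+\en(\beta')-\en(\beta))+o(n)\big).
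\]
Since $\en$ is continuous (Lemma \ref{l:cont}), this is exponentially small for $\beta'$ close to $\beta$. By \eqref{eq:ent} and Lemma \ref{l:rigid}, $\nu$ is a mixture of elements of $M$.

\emph{The local phases agree.} Let $f_{l,R}$ be the average of $f_l^x$ over $x\in B_R$. Correlations under $\mu^\psi$ decay by Lemma \ref{l:gap}, so $f_{l,R}\to\mu^\psi(f_l)$ in $L^2(\mu^\psi)$ as $R\to\infty$. Also $\av{f_{l,R}}=\av{f_l}+o(1)$ uniformly as $n\to\infty$. Use (H2) to compare $\av{f_{l,R}}$ with $f_{l,R}^i$ at a uniformly chosen vertex $i$. With $y\sim o$, this yields
\begin{multline*}
\limsup_n\nu_n\big(\dist_n(\cdot,M)\big)\le C\gamma^{-1/2}\sum_l2^{-l}\nu\big((f_{l,R}^o-f_{l,R}^y)^2\big)^{1/2}\\
+\nu\Big(\inf_\psi\sum_l2^{-l}|f_{l,R}-\mu^\psi(f_l)|\Big).
\end{multline*}
The right side tends to zero as $R\to\infty$, contradicting the definition of $\nu_n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:stay}}
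There is $\eta>0$, independent of $n$, such that $\dist_n(\cdot,M)$ changes by at most $\varepsilon/2$ when the angles move by at most $\eta$ on average. Choose $\tau>0$ so small that $K\tau$ plus the mean of $\sup_{s\le\tau}|W_1(s)|$ is less than $\eta/2$. By Cram\'er's theorem, the average displacement during a time interval of length $\tau$ exceeds $\eta$ with exponentially small probability. The first assertion follows from stationarity, Proposition \ref{p:ld} with $\varepsilon/2$, and a union bound over the multiples of $\tau$ in $[0,e^{cn}]$, with $c$ small. The second follows from \eqref{eq:ent}, since $\Ent(\bP_{\nu_n}|\bP_{\pi_n})=\Ent(\nu_n|\pi_n)$. \qed

\section{The dynamics along $M$}\label{s:phase}

We work under the assumptions of Theorem \ref{t:phase}. Shift time by $t_n$, and let $\bP_n$ be the law of the shifted path on $[0,nT]$.

\subsection{Comparison with a reversible process}
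In case (b), we use that the law at a late time is almost stationary even if the process has not mixed. This point of view is developed in \cite{LMRRW}.

\begin{lemma}\label{l:rev}
There are smooth positive densities $\tilde\nu_n$ on $\T^n$, under which $\dist_n(\cdot,M)\to0$ in probability, with the following property. Let $\bQ_n$ be the law on $[0,nT]$ of the stationary solution of $\dd\theta=\frac12\nabla\log\tilde\nu_n\dd t+\dd W$. Then $\bP_n\ll\bQ_n$, and for every $\eta>0$ there is $\eta'>0$ such that, for large $n$ and all events $A$,
\[
\bQ_n(A)\le\eta'\quad\Longrightarrow\quad\bP_n(A)\le\eta .
\]
\end{lemma}

\begin{proof}
In case (a) take $\tilde\nu_n=\pi_n$. The claim follows from Proposition \ref{p:ld} and \eqref{eq:ent}, because relative entropy decreases in time.

In case (b) let $\tilde\nu_n$ be the law at time $t_n$. Let $u_t$ be the density with respect to $\pi_n$ of the law at time $t$ (before the shift), and let $L=\frac12\Div\nabla$ be the generator. By It\^o's formula, the logarithm of the Girsanov density of \eqref{eq:sde} with respect to Brownian motion on $[0,1]$ is
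\[
\frac12\log\frac{\pi_n(\theta(1))}{\pi_n(\theta(0))}-\int_0^1\sum_i\Big(\frac14\partial_ih_i+\frac18h_i^2\Big)\dd s=O(n).
\]
Hence $e^{-Cn}\le u_t\le e^{Cn}$ for $t=1$, and so for all $t\ge1$.

By Stein's theorem \cite[Chapter III]{Ste}, a symmetric Markov semigroup extends to a holomorphic semigroup of contractions of $L^p$ in the sector $|\arg z|<\frac\pi2(1-|2/p-1|)$. Take $p=1+1/n$. The angle is $\pi/(n+1)$, and $\norm{u_1}_{L^p}\le\norm{u_1}_\infty^{1-1/p}\le C$. Cauchy's formula gives $\norm{Lu_t}_{L^p}\le Cn/(t-1)$. Therefore
\[
\int|\nabla\log u_t|^2u_t\dd\pi_n=-2\int(Lu_t)\log u_t\dd\pi_n\le\frac{Cn^2}{t-1}.
\]
The laws $\bP_n$ and $\bQ_n$ have the same initial distribution, and their drifts differ by $\frac12\nabla\log u_{t_n}$. By Girsanov's theorem they are equivalent, and $\Ent(\bQ_n|\bP_n)\le CTn^3/(t_n-1)\to0$. Pinsker's inequality concludes the proof.
\end{proof}

We recall the forward--backward decomposition of Lyons and Zheng \cite{LyZ}. Let $X$ be a smooth vector field on $\T^n$. Under $\bQ_n$, its Stratonovich integral satisfies
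\begin{equation}\label{eq:lz}
\int_0^sX\circ\dd\theta=\tfrac12N_s-\tfrac12\big(N^*_{nT}-N^*_{nT-s}\big).
\end{equation}
Here $N$ and $N^*$ are martingales for the process and for its time reversal, each with bracket $\int|X|^2\dd s$ along the corresponding path. By Doob's inequality,
\begin{equation}\label{eq:doob}
\bQ_n\Big[\sup_{s\le nT}\Big|\int_0^sX\circ\dd\theta\Big|^2\Big]\le CnT\,\tilde\nu_n(|X|^2).
\end{equation}

\subsection{Proof of Theorem \ref{t:phase}}
For symmetric $f$ one has $|\nabla\av f|^2\le C_f/n$. By \eqref{eq:lz}, the processes $t\mapsto\av f(\theta(nt))$ are tight in $C([0,T])$ under $\bQ_n$. So are the processes $t\mapsto\dist_n(\theta(nt),M)$. The latter tend to zero at each fixed time, by stationarity. Hence
\begin{equation}\label{eq:unif}
\sup_{t\le T}\dist_n(\theta(nt),M)\to0
\end{equation}
in $\bQ_n$-probability, and by Lemma \ref{l:rev} in $\bP_n$-probability.

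Let $G$ be the orthogonal projection of $\one$ on $\cG$. By \eqref{eq:D},
\begin{equation}\label{eq:G}
(\one,G)=\norm G^2=1/D .
\end{equation}
By Theorem \ref{t:hodge}, $\one-G\in\cC$. Given a small $\varepsilon>0$, choose symmetric $f$ and $U$, with $\Div U=0$, such that
\[
\norm{\Grad f-G}\le\varepsilon,\qquad\norm{V-G}\le\varepsilon,\qquad\text{where }V=\one-\bar U .
\]
The isometry $F\mapsto F(-\,\cdot)$ fixes $\one$ and preserves both gradients and divergence-free fields. It therefore fixes $G$, and we may take $f$ odd and $U$ even in $\theta$.

Write $g'=\sum_x\partial_xg$ for the derivative of a local function along rotations, and put
\[
q=\mu(f')=(\one,\Grad f)=1/D+O(\varepsilon).
\]
On the set $\{r_n>r/2\}\subset\T^n$, define the corrected phase and a vector field by
\[
\Theta=q\Psi_n+\av f(\hat\theta),\qquad V^n_i=1-\sum_jU_i^j(\hat\theta).
\]
Only the gradient and the increments of $\Theta$ will be used. Since $\partial_i\Psi_n=\cos\hat\theta_i/(nr_n)$,
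\begin{align*}
n\,\partial_i\Theta&=\sum_j(\partial_if^j)(\hat\theta)+\big(q-\av{f'}(\hat\theta)\big)\frac{\cos\hat\theta_i}{r_n},\\
\Div V^n&=\frac1{nr_n}\sum_{i,j}\cos\hat\theta_i\,(U_i^j)'(\hat\theta).
\end{align*}
In the second line we used that $\sum_ih_i=0$, that $\Div U^j=0$, and that the $h_i$ are invariant under rotations.

The functions $f$ and $\cos\theta_o\,(\bar U_o)'$ are odd, so they have zero mean under $\mu$. By (H1) and \eqref{eq:lln}, along any sequence with $\dist_n(\theta,M)\to0$,
\begin{equation}\label{eq:four}
\begin{gathered}
\av f(\hat\theta)\to0,\qquad\Div V^n\to0,\qquad n^{-1}|V^n|^2\to\norm V^2,\\
n\,|\nabla\Theta-n^{-1}V^n|^2\to\norm{\Grad f-V}^2\le4\varepsilon^2 .
\end{gathered}
\end{equation}
These four quantities are bounded on $\{r_n>r/2\}$, uniformly in $n$.

Let $\chi\in[0,1]$ be a smooth function of $r_n$, equal to $0$ for $r_n\le2r/3$ and to $1$ for $r_n\ge3r/4$. By \eqref{eq:unif}, with probability tending to one $r_n>3r/4$ along the whole path. On that event, under $\bP_n$,
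\begin{multline*}
\Theta(\theta(nt))-\Theta(\theta(0))=\frac1n\int_0^{nt}\chi V^n\cdot\dd W+\frac1{2n}\int_0^{nt}\chi\Div V^n\dd s\\
+\int_0^{nt}\chi\,\big(\nabla\Theta-n^{-1}V^n\big)\circ\dd\theta .
\end{multline*}
We apply \eqref{eq:unif} and \eqref{eq:four} to each term. The first is a continuous martingale whose bracket tends to $t\norm V^2$ in probability, so it converges in law to $\norm V\,W$. The second tends to zero uniformly. By \eqref{eq:doob}, the supremum of the third has second moment at most $CT\varepsilon^2+o(1)$ under $\bQ_n$. By Lemma \ref{l:rev}, it tends to zero in $\bP_n$-probability when $n\to\infty$ and then $\varepsilon\to0$.

The left side differs by a uniform $o(1)$ from $q$ times the increment of $\Psi_n$. Since $\norm V^2/q^2\to D$ as $\varepsilon\to0$, the theorem follows. \qed

\subsection{Proof of Proposition \ref{p:D}}
The space $\cG$ contains the fields $(\varphi(\theta_x))_x$ with $\int_\T\varphi=0$, that is, with $\varphi$ orthogonal to $1/\rho$ in $L^2(\rho)$. The projection of $\one$ on these fields has squared norm $1-4\pi^2/\int\rho^{-1}$. By \eqref{eq:G}, this is the lower bound.

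Let $\xi=\beta|\sum_{y\sim o}e^{i\theta_y}|$, and let $\varpi$ be the conditional density of $\theta_o$ given its neighbors. Then $\int\varpi^{-1}\dd\theta_o=4\pi^2I_0(\xi)^2$. The field whose only component is $U_o=(2\pi I_0(\xi)^2\varpi)^{-1}$ is divergence free, and $\norm{\one-\bar U}^2=1-\E[I_0(\xi)^{-2}]$. This is the upper bound.

Now let $d\to\infty$, noting that $K_c(d)\to1$. Let $x_R=\int m_R^b\cos/\int m_R^b$ and $x_{-1}=1$. Uniformly in $R$, we have $m_{R+1}=1+\beta x_R\cos+O(d^{-2})$. Hence $m_{R+1}^b=e^{2Kx_R\cos}+O(1/d)$ and
\[
x_{R+1}=(I_1/I_0)(2Kx_R)+O(1/d).
\]
The limiting map is increasing and concave, and $r_\infty$ attracts $(0,1]$. So $\lim_Rx_R\to r_\infty$, and $\rho$ converges uniformly to the density proportional to $e^{2Kr_\infty\cos}$. The same is true of $P(\alpha,\cdot)$. The neighbors of $o$ are independent given $\theta_o$, so $\xi\to2Kr_\infty$ in probability. Both bounds therefore tend to $1-I_0(2Kr_\infty)^{-2}$. \qed

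\section{The decomposition on the tree}\label{s:hodge}

For $F\in\cF$ and symmetric $U$, equivariance gives $(F,\bar U)=\sum_x\E[F_xU_x]$. Integration by parts then shows that $\cG\perp\cC$. We fix $F\in\cF$ orthogonal to $\cC$ and prove that $F\in\cG$. The formula for $1/D$ then follows from \eqref{eq:G}. In this section constants may depend on $F$.

For neighbors $x',x$, let $\cT_{x'x}$ be the half-tree of vertices closer to $x$ than to $x'$. Depths in $\cT_{x'x}$ are measured from $x$. The next two lemmas are proved in Appendix B.

\begin{lemma}\label{l:decay}
\textup{(i)} Condition $\mu$ on any value of $\theta_{x'}$. Let $g$ be a centered function of the spins at depths $0$ and $1$ in $\cT_{x'x}$. Its conditional expectation given the spins at depth at least $k$ has norm at most $Cb^{-k/2}\norm g$.

\textup{(ii)} Let $y\sim o$, and let $g(\theta_o,\theta_y)$ have zero conditional mean given either variable. Then $\norm{\E_{B_R^c}g}\le Cb^{-R}\norm g$.
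\end{lemma}

\begin{lemma}\label{l:poinc}
For $R\ge1$, let $C_R(\theta)$ be the best constant in the Poincar\'e inequality
\[
\Var(g\,|\,\theta_{B_R^c})\le C_R\sum_{x\in B_R}\E_{B_R^c}|\partial_xg|^2 .
\]
Then $C_R\le e^{CR}$. For every $p>0$ there is $C_p'$ such that $\mu(C_R>C_p'b^{R/5})\le C_p'e^{-pR}$.
\end{lemma}

\subsection{An orthogonal expansion over subtrees}
For a subtree $S$ with $|S|\ge2$, put
\[
H_S=\{g\in L^2(\theta_S):\ \E_{S\setminus y}\,g=0\text{ for every leaf }y\text{ of }S\}.
\]
By the Markov property, $g\in H_S$ has zero conditional mean when one resamples the half-tree that starts at a leaf of $S$ and points away from $S$. A subtree that does not contain $S$ misses one of these half-trees. Hence
\begin{equation}\label{eq:orth}
H_S\perp L^2(\theta_{S'})\qquad\text{for every subtree }S'\not\supset S .
\end{equation}
In particular, the spaces $H_S$ are mutually orthogonal, and they are orthogonal to all functions of one spin.

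Every $g\in L^2(\theta_S)$ is a sum of functions of one spin and of elements of $H_{S'}$ with $S'\subset S$. When $S$ is an edge, this holds because the sum of the two one-spin spaces is closed, by Lemma \ref{l:gap}. When $|S|\ge3$, the projections $\E_{S\setminus y}$ at the leaves commute on $L^2(\theta_S)$. So $\prod_y(1-\E_{S\setminus y})g\in H_S$, and we conclude by induction.

\subsection{The potential of $F$}
Let $U$ be a local field with $\Div U=0$. Then $\sum_x\E[F_xU_x]=0$, because averaging $U$ over the automorphisms fixing $o$ does not change this sum. We can therefore define
\[
\ell(\Div U)=-\sum_x\E[F_xU_x]
\]
for all local fields $U$. If $F$ were the gradient of a function $\Phi$, then $\ell(g)$ would be $\E[\Phi g]$.

Let $\Lambda$ be finite, and let $g$ be smooth and local with $\E_{\Lambda^c}g=0$. Solving an elliptic equation on $\T^\Lambda$, with the other spins as parameters, gives a smooth local $v$ with $g=\Div\nabla_\Lambda v$. It satisfies $\E|\nabla_\Lambda v|^2\le\E[C_\Lambda g^2]$, where $C_\Lambda(\theta)$ is the conditional Poincar\'e constant in $\Lambda$. This constant is bounded for fixed $\Lambda$. Thus
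\begin{equation}\label{eq:ell0}
|\ell(g)|\le\norm F\,|\Lambda|^{1/2}\,\E[C_\Lambda g^2]^{1/2}.
\end{equation}
By density, $\ell$ and \eqref{eq:ell0} extend to the space $\cD$ of local $g\in L^2$ such that $\E_{\Lambda^c}g=0$ for some finite $\Lambda$. The functional $\ell$ is invariant under automorphisms.

Write $g_R=\E_{B_R^c}g$. By \eqref{eq:ell0} and Lemma \ref{l:poinc}, for every $p$ and every local $g\in L^2$,
\begin{equation}\label{eq:ell1}
|\ell(g-g_R)|\le C(p)\Big(b^{3R/5}\norm g+e^{-pR}\norm{\E_{B_R^c}[g^2]}_\infty^{1/2}\Big).
\end{equation}
The conditional density of $s$ spins given all the others lies between $C^{-s}$ and $C^s$. So, if $g$ depends on $s$ spins, all of them in $B_R$,
\begin{equation}\label{eq:sup}
\norm{\E_{B_R^c}[g^2]}_\infty\le C^s\norm g^2 .
\end{equation}

Call a local $g\in L^2$ \emph{neutral} if $\norm{g_R}=O(b^{-R})$. For such $g$, apply \eqref{eq:ell1} to $g_R$ at radius $R+1$. It shows that $\sum_R|\ell(g_R-g_{R+1})|<\infty$. We set
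\[
\ell(g)=\lim_{R\to\infty}\ell(g-g_R),
\]
which extends $\ell$ linearly from $\cD$ to all neutral functions. If $y\sim o$, then $B_R$ is contained in the ball $B$ of radius $R+1$ around $y$. By \eqref{eq:ell1} centered at $y$, $\ell(g_R-\E_{B^c}g_R)\to0$. So the extension does not depend on the root, and it is again invariant.

Say that $o$ is \emph{central} in $S$ if it is the midpoint, or an endpoint of the middle edge, of a longest path in $S$.

\begin{lemma}\label{l:apriori}
The elements of each $H_S$ are neutral. Moreover, let $A>0$, $\delta\ge1$ and $R_0\ge\delta/2+1$. Let $g$ be a sum of elements of spaces $H_S$, where $o$ is central in $S$, $\diam S=\delta$ and $|S|\le AR_0$. Then
\[
|\ell(g)|\le C(A)\,b^{3R_0/5}\norm g .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:two}
\norm{g_R}\le Cb^{-(R-R_0)}\norm g\qquad(R\ge R_0).
\end{equation}
For $\delta=1$ this is Lemma \ref{l:decay}(ii). Otherwise let $t=\lfloor\delta/2\rfloor$ and condition on $\theta_{B_{t-1}}$. The half-trees starting at the vertices $|x|=t$ become independent, and $g$ depends only on their first two levels. Each $S$ meets at least two of these half-trees and has a leaf in each one it meets. Hence the Hoeffding decomposition of $g$ with respect to the half-trees has no terms of order zero or one.

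Conditioning further on $\theta_{B_R^c}$ acts as a tensor product of contractions, one for each half-tree. Each factor fixes constants and maps centered functions to centered functions. On the latter it has norm at most $Cb^{-(R-t)/2}$, by Lemma \ref{l:decay}(i). Each Hoeffding term of $g$ gains this factor at least twice, and the images remain orthogonal. This proves \eqref{eq:two}, and with it neutrality.

At most $C^s$ subtrees of size at most $s$ contain $o$. So \eqref{eq:sup} and orthogonality give $\E_{B_R^c}[g^2]\le C^{AR_0}\norm g^2$ for $R\ge R_0$. Write
\[
\ell(g)=\ell(g-g_{R_0})+\sum_{R\ge R_0}\ell(g_R-g_{R+1}).
\]
By \eqref{eq:ell1} and \eqref{eq:two},
\[
|\ell(g)|\le C(p)\norm g\sum_{R\ge R_0}\Big(b^{3R/5}b^{-(R-R_0)}+C^{AR_0}e^{-pR}\Big).
\]
It remains to take $p$ large in terms of $A$.
\end{proof}

In particular, $\ell$ is bounded on each $H_S$. Let $\Phi_S\in H_S$ represent it, so that $\ell(g)=\E[\Phi_Sg]$ for $g\in H_S$. The family $(\Phi_S)$ is equivariant.

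\subsection{Control on the leaves}

\begin{proposition}\label{p:leaf}
$\displaystyle\sum_{S:\ o\text{ is a leaf of }S}\norm{\Phi_S}^2<\infty$.
\end{proposition}

\begin{proof}
We use the mass transport principle \cite[Chapter 8]{LyP} in the following form. Let $S$ range over an invariant family of subtrees. Let $\mathsf A(S)$ and $\mathsf A'(S)$ be equivariantly chosen sets of vertices of $S$, or of directed edges of $S$, with $|\mathsf A(S)|\le a|\mathsf A'(S)|$. Then, for any fixed vertex or directed edge $e$,
\begin{equation}\label{eq:mtp}
\sum_{S:\,e\in\mathsf A(S)}\norm{\Phi_S}^2\le a\sum_{S:\,e\in\mathsf A'(S)}\norm{\Phi_S}^2 .
\end{equation}
To see this, send mass $\norm{\Phi_S}^2/|\mathsf A'(S)|$ from each element of $\mathsf A(S)$ to each element of $\mathsf A'(S)$.

Fix $o'\sim o$, an integer $k\ge2$ to be chosen below, and an arbitrary integer $s\ge1$. For $j\ge0$ let
\[
\cS_j=\{S:\ 2k<\diam S\le s+jk,\ \ |S|\le s+jb^{k+1}\}.
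\]
Let $N_j^2$ be the sum of $\norm{\Phi_S}^2$ over the $S\in\cS_j$ in which $o$ is a leaf attached to $o'$.

\emph{Step 1: growth of $N_j$.} Apply Lemma \ref{l:apriori} with $R_0=\lceil(s+jk)/2\rceil+1$ and $A=2b^{k+1}$. Take for $g$ the sum of the $\Phi_S$ over the $S\in\cS_j$ of a given diameter in which $o$ is central. Since $\ell(g)=\norm g^2$, we get $\norm g^2\le C(s,k)b^{3jk/5}$. Sum over the diameters, and use \eqref{eq:mtp} to pass from central vertices to all vertices. This costs a factor polynomial in $j$, so
\begin{equation}\label{eq:growth}
N_j\le C(s,k)\,b^{jk/3}.
\end{equation}

\emph{Step 2: counting edges near leaves.} Define the \emph{height} of a directed edge $(x',x)$ of $S$ as the largest depth in $S\cap\cT_{x'x}$. We claim that if $\diam S>2k$, the number of directed edges of height at most $k$ is at most $k+1$ times the number of leaves.

Two half-trees are nested, or disjoint, or cover $\cT$. Consider two distinct directed edges of $S$ with the same height, at most $k$. Their half-trees cannot be nested, since the heights would then differ. They cannot cover $\cT$, since this would give $\diam S\le2k$. So they are disjoint. Each of them contains a leaf of $S$, and the claim follows. By \eqref{eq:mtp},
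\begin{equation}\label{eq:near}
\sum_{S\in\cS_j:\ (o',o)\text{ has height}\,\le k\text{ in }S}\norm{\Phi_S}^2\le(k+1)N_j^2 .
\end{equation}

\emph{Step 3: the recursion.} Let $g$ be the sum of the $\Phi_S$ that appear in $N_j^2$, so that $\ell(g)=\norm g^2=N_j^2$. Let $\Lambda$ be the set of vertices of depth less than $k$ in $\cT_{o'o}$, and let $\tilde g=\E_{\Lambda^c}g$. By \eqref{eq:ell0},
\[
|\ell(g-\tilde g)|\le C(k)N_j .
\]
Given the spins outside $\cT_{o'o}$, the function $g$ is a centered function of $\theta_o$. Lemma \ref{l:decay}(i) gives $\norm{\tilde g}\le Cb^{-k/2}N_j$.

We next locate the components of $\tilde g$. The function $\E_{\Lambda^c}\Phi_S$ depends only on the spins in $S$ and on those of depth at most $k$ in $\cT_{o'o}$. It is still centered under resampling of the half-tree at any leaf of $S$. For the leaf $o$, this holds because $\Lambda\subset\cT_{o'o}$. For another leaf, it holds because its half-tree neither meets nor is adjacent to $\cT_{o'o}$, so the two resamplings commute.

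As in \eqref{eq:orth}, it follows that $\E_{\Lambda^c}\Phi_S$ has no one-spin part and has components only in spaces $H_{S'}$ with $S'\supset S$. Each such $S'$ belongs to $\cS_{j+1}$, and $(o',o)$ has height at most $k$ in it. By the Cauchy--Schwarz inequality and \eqref{eq:near}, $|\ell(\tilde g)|\le\sqrt{k+1}\,N_{j+1}\norm{\tilde g}$. Altogether,
\[
N_j\le C(k)+C\sqrt{k+1}\,b^{-k/2}N_{j+1}.
\]
Choose $k$ such that $C\sqrt{k+1}\,b^{-k/2}\le b^{-2k/5}$, and iterate. The remainder tends to zero by \eqref{eq:growth}, since $2/5>1/3$. Hence $N_0\le C(k)/(1-b^{-2k/5})$, uniformly in $s$. Let $s\to\infty$. Only finitely many subtrees of diameter at most $2k$ contain $o$, so the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:hodge}}
For $S\ni o$, let $H_S^o$ be defined like $H_S$, but with no condition at $o$. In particular $H^o_{\{o\}}=L^2(\theta_o)$, and $H_S\subset H_S^o$. By the arguments of Subsection 5.1, the spaces $H_S^o$ are mutually orthogonal, and every smooth local function is a finite sum of smooth elements of them. Let $\Pi_s$ be the projection on $\bigoplus_{|S|\le s}H_S^o$. Then $\Pi_s$ tends strongly to the identity.

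Write $\Div_ou=\partial_ou+h_ou$. For $y\sim o$, put $\sigma_y=\partial_o\log P(\theta_o,\theta_y)$. These functions are bounded, $\E[\sigma_y|\theta_o]=0$, and
\[
h_o=\frac{\rho'}{\rho}(\theta_o)+\sum_{y\sim o}\sigma_y .
\]
Let $u\in H_S^o$ be smooth. Then
\begin{equation}\label{eq:split}
\Div_ou=v+\sum_{y\sim o,\ y\notin S}\sigma_yu,\qquad v\in H_S^o,\qquad\sigma_yu\in H^o_{S\cup y}.
\end{equation}
The only point to check is that $v$ is centered at a leaf $y\sim o$ of $S$. This follows from $\E_{S\setminus y}[\partial_ou+\sigma_yu]=\partial_o\E_{S\setminus y}u=0$.

The function $\Div_ou$ is orthogonal to every function that does not depend on $\theta_o$. If $|S|\ge2$, it is also orthogonal to functions of $\theta_o$, because $\E[\varphi(\theta_o)\Div_ou]=-\E[\varphi'(\theta_o)u]=0$. In that case it has no one-spin part, and
\begin{equation}\label{eq:rep}
\E[F_ou]=-\ell(\Div_ou)=-\sum_{S'\ni o}\E[\Phi_{S'}\Div_ou].
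\end{equation}
By \eqref{eq:split}, only $S'=S$ and $S'=S\cup y$ contribute to the sum.

Define
\[
\Phi^{(s)}=\sum_{S\ni o,\ 2\le|S|\le s}\Phi_S,\qquad
X_s=\sum_{y\sim o}\ \sum_{\substack{S\ni o,\ |S|=s+1\\ y\text{ leaf of }S}}\E_{S\setminus y}[\sigma_y\Phi_S].
\]
The general term of $X_s$ lies in $H^o_{S\setminus y}$, so for fixed $y$ the terms are orthogonal. Proposition \ref{p:leaf} implies that $\norm{X_s}\to0$.

Let $s\ge2$. For smooth $u\in H^o_S$, \eqref{eq:split} and \eqref{eq:rep} give
\[
-\E[\Phi^{(s)}\Div_ou]=
\begin{cases}
-\E[X_1u],&|S|=1,\\
\E[F_ou],&2\le|S|<s,\\
\E[(F_o+X_s)u],&|S|=s,\\
0,&|S|>s.
\end{cases}
\]
Thus, in the sense of weak derivatives,
\begin{equation}\label{eq:weak}
\partial_o\Phi^{(s)}=(\Pi_s-\Pi_1)F_o+X_s-X_1\in L^2 .
\end{equation}
Consider the local function $\sum_{S\ni o,\,2\le|S|\le s}\Phi_S/|S|$, and mollify it in every coordinate. This gives symmetric functions $f$ for which $(\Grad f)_o$ is the mollification of \eqref{eq:weak}. Hence \eqref{eq:weak} is the $o$-component of an element of $\cG$. Letting $s\to\infty$, we find that
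\[
F-(\varphi(\theta_x))_{x}\in\cG,\qquad\text{where }\varphi(\theta_o)=\Pi_1F_o+X_1 .
\]
In particular $(\varphi(\theta_x))_x$ is orthogonal to $\cC$. Test it against the divergence-free field whose only component is $U_o=1/\varpi$, where $\varpi$ is the conditional density of $\theta_o$ given its neighbors. This gives $\int_\T\varphi=0$. So $\varphi$ is the derivative of a function on $\T$, and $(\varphi(\theta_x))_x\in\cG$. Therefore $F\in\cG$. \qed

\appendix

\section{The fixed point equation}

\subsection{Correlation inequalities}

\begin{lemma}[\cite{Gin,MMP}]\label{l:gin}
Let $\Lambda$ be finite. Let $\theta,\theta'\in\T^\Lambda$ be independent, with densities proportional to $\exp\sum_aJ_a\cos(a\cdot\theta)$ and $\exp\sum_aJ_a\cos(a\cdot\theta'-\phi_a)$. Here $a$ runs over a finite list of integer vectors, $J_a\ge0$ and $\phi_a\in\mathbb R$. Then every finite product of factors
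\[
\cos(a\cdot\theta)\pm\cos(a\cdot\theta'-\phi),\qquad a\in\Z^\Lambda,\ \phi\in\mathbb R,
\]
has nonnegative mean. In particular:
\begin{itemize}
\item[(i)] the mean of $\cos(a\cdot\theta)$ is nondecreasing in all the couplings;
\item[(ii)] it is at least the modulus of the mean of $e^{ia\cdot\theta'}$.
\end{itemize}
\end{lemma}

\begin{proof}
Substitute $\theta=u-v$ and $\theta'=u+v$, which preserves Haar measure. Each factor becomes $2g(u)g(v)$, with $g(u)=\cos(a\cdot u-\phi/2)$ or $g(u)=\sin(a\cdot u-\phi/2)$. After expanding the exponentials, the mean is a sum of squares with nonnegative coefficients.
\end{proof}

\subsection{Proof of Proposition \ref{p:m}}
The normalized $m_R^b$ is the density of the top spin in a $b$-ary tree with boundary condition $0$ at depth $R+1$. By Lemma \ref{l:gin}(ii), its Fourier coefficients decrease with $R$. The $m_R$ are even, equicontinuous and bounded above and below. So they converge to a fixed point $m$.

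Write $I_j=I_j(\beta)$. Let $\cA$ be the class of positive continuous functions on $\T$ whose Fourier coefficients are nonnegative, even, nonincreasing in $|j|$ and log-concave. It is stable under products, convolutions and positive uniform limits. It contains $\kappa$, because $(I_j)$ is proportional to the law of a difference of two independent Poisson variables. Hence $m_R,m\in\cA$.

Consider an element of $\cA$ with coefficients $a(j)$, where $a(0)=1$, and put $A=a^{*b}$. Its image under $\sS$ has coefficients $I_jA(j)/(I_0A(0))$. If $x=a(1)$, then $a(j)\le x^{|j|}$. So the first coefficient $x'$ of the image satisfies
\begin{equation}\label{eq:x}
x'\ge\frac{bI_1}{I_0}\,x\Big(\frac{1-x}{1+x}\Big)^b .
\end{equation}
For $K>K_c$, this prevents the first coefficient of $m_R$, which is positive, from tending to zero. So $m$ is nonconstant. For a nonconstant fixed point in $\cA$, the sequences $a$ and $a^{*b}$ have the same support, so $a>0$ on $\Z$.

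For a positive summable log-concave sequence $a$, let $\varrho(j)=a(j+1)/a(j)$. For every $N\ge1$,
\begin{equation}\label{eq:ratio}
\frac1N\,\varrho(\lfloor j/N\rfloor)\le\frac{a^{*N}(j+1)}{a^{*N}(j)}\le N\varrho(\lfloor j/N\rfloor).
\end{equation}
Indeed, an $N$-tuple with sum $j+1$ has an entry larger than $\lfloor j/N\rfloor$. Lowering this entry by one divides the weight of the tuple by at most $\varrho(\lfloor j/N\rfloor)$, and this operation is at most $N$-to-one. The lower bound is obtained by raising an entry that is at most $\lfloor j/N\rfloor$.

For $j=0$ and $N=b$ the upper bound is strict, since a tuple with a negative entry has fewer than $b$ preimages. So a nonconstant fixed point satisfies $x<(bI_1/I_0)x$, that is, $K>K_c$. \qed

\subsection{The linearized operator}
Let $a$ be positive, even, summable and log-concave, and let $c=a^{*(b-1)}$. Define a Markov kernel on $\Z$ by
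\[
Q(j,l)=\frac{a(l)\,c(j-l)}{A(j)} .
\]
This is the law of one of $b$ independent variables with weights $a$, given that their sum is $j$. So it has mean $j/b$. By log-concavity, $Q(j+1,l)/Q(j,l)$ is nondecreasing in $l$, as in \cite{Efr}, and it is not constant. Consequently
\[
T(j,l)=b\sum_{l'>l}\big(Q(j+1,l')-Q(j,l')\big)
\]
is a stochastic matrix with strictly positive entries. With $\nabla f(j)=f(j+1)-f(j)$, summation by parts gives, for $f$ of polynomial growth,
\begin{equation}\label{eq:QT}
\nabla Qf=b^{-1}T\nabla f .
\end{equation}

\begin{lemma}\label{l:gap}
On centered functions in $L^2(\rho)$, the operator $P$ has norm at most $1/b$.
\end{lemma}

\begin{proof}
Let $a$ be the coefficients of $m$, and let $\varphi_f(\alpha)=m(\alpha)^{-1}\sum_ja(j)f(j)e^{ij\alpha}$. The fixed point equation gives $P\varphi_f=\varphi_{Qf}$. If $f$ has finite support, \eqref{eq:QT} shows that $P^N\varphi_f$ is within $O(b^{-N})$ of a constant, uniformly on $\T$. These functions $\varphi_f$ are dense and $P$ is self-adjoint, so the spectral theorem concludes the proof.
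\end{proof}

\subsection{Uniqueness and continuity}

\begin{lemma}\label{l:uniq}
The only nonconstant fixed point of $\sS$ in $\cA$ is $m$.
\end{lemma}

\begin{proof}
Let $a$ and $\tilde a$ be the coefficients of two such fixed points. Put $f=\log(\tilde a/a)$ and $g=\nabla f$. Then $g(-1-j)=-g(j)$, and $f=\log(\tilde A/A)$ up to a constant. By \eqref{eq:ratio}, $|g(j)|\le|g(\lfloor j/b\rfloor)|+2\log b$. Hence $g(j)=O(\log|j|)$.

For $t\in[0,1]$, let $Q_t$, $T_t$ and $\varrho_t$ be associated with $a_t=a^{1-t}\tilde a^t$. We have $\partial_t\log a_t^{*b}=bQ_tf$. By \eqref{eq:QT},
\[
g=\bar Tg,\qquad\bar T=\int_0^1T_t\dd t .
\]

We show that $\bar T$ drifts toward the origin. The sequence $a_t(j)/I_j$ is even and log-concave, and $I_{l+1}/I_l\sim\beta/(2l)$ as $l\to\infty$. Let $j$ be large and $i=\lfloor j/(3(b-1))\rfloor$. For $l\ge2j/3$, \eqref{eq:ratio} with $N=b-1$ gives
\[
\frac{Q_t(j,l+1)}{Q_t(j,l)}\le(b-1)\frac{\varrho_t(l)}{\varrho_t(i)}\le(b-1)\frac{I_{l+1}/I_l}{I_{i+1}/I_i}\le\frac23 .
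\]
For $l\le0$, we have $Q_t(j,l-1)/Q_t(j,l)\le\varrho_t(0)\le I_1/I_0<1$. Moreover,
\[
T_t(j,l)\le b\min\Big\{\sum_{l'>l}Q_t(j+1,l'),\ \sum_{l'\le l}Q_t(j,l')\Big\}.
\]
So $\bar T(j,l)$ decays geometrically in the distance from $l$ to $[0,2j/3]$, uniformly for large $j$. By symmetry,
\[
\sum_l\bar T(j,l)|l|\le\tfrac23|j|+C\qquad\text{for all }j\in\Z .
\]
For $\varepsilon>0$, the function $g(j)-\varepsilon|j|$ attains its maximum. By the last display and $g=\bar Tg$, every maximizer satisfies $|j|\le3C$. Letting $\varepsilon\to0$, we see that $g$ attains its supremum. Since $\bar T$ has positive entries, $g$ is constant. By antisymmetry $g=0$.
\end{proof}

For $\lambda>0$, let $\sS^\lambda m$ be the normalized $\kappa*(e^{\lambda\cos}m^b)$. Its iterates starting from $1$ describe trees with free boundary in the external field $\lambda$. By Lemma \ref{l:gin}(i), they converge to a nonconstant fixed point $m^\lambda\in\cA$.

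\begin{lemma}\label{l:cont}
For $K>K_c$, the function $m$ depends continuously on $K$, and $m^\lambda\to m$ uniformly as $\lambda\downarrow0$. Hence $\en$ is continuous, and the edge correlation of the free state in the field $\lambda$ tends to $\en(\beta)$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:x} also holds for $\sS^\lambda$, since $0\le I_j(\lambda)\le I_0(\lambda)$. It bounds the first coefficient of any nonconstant fixed point in $\cA$ from below, uniformly in $\lambda\ge0$ and locally uniformly in $K>K_c$. Both families are equicontinuous, and each of their limit points is therefore a nonconstant fixed point of $\sS$ in $\cA$. Apply Lemma \ref{l:uniq}.
\end{proof}

\section{Mixing estimates on the tree}

\subsection{Proof of Lemma \ref{l:decay}}
Fix a half-tree with top vertex $x$. For $k\ge1$, let $Y_k^x$ be the density with respect to $\rho$ of $\theta_x$, given the spins at depth $k$. Equivalently, $Y_k^x(\alpha)$ is the likelihood ratio of these spins under $\theta_x=\alpha$. By Bayes' formula,
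\begin{equation}\label{eq:bp}
Y_{k+1}^x=\frac1Z\prod_{y\text{ child of }x}PY_k^y,\qquad Z=\int\prod_yPY_k^y\dd\rho,
\end{equation}
where $PY_0^y=P(\cdot,\theta_y)/\rho(\theta_y)$. All these functions are equicontinuous and bounded above and below, uniformly in $k$. Put
\[
v_k=\E\norm{Y_k^x-1}^2_{L^2(\rho)},\qquad\epsilon_k^x=\norm{PY_k^x-1}_\infty\le C\norm{Y_k^x-1}_{L^2(\rho)} .
\]
Since $\mu$ has trivial tail (Lemma \ref{l:rigid}), $v_k\to0$.

To obtain the rate we expand \eqref{eq:bp}, as is usual in the reconstruction problem \cite{JM}. Let $\tilde\E$ be the law under which the groups of observed spins below the different children are independent, with their true marginals. The true law has density $Z$ with respect to it. Under $\tilde\E$, the functions $z_y=PY_k^y-1$ are independent, bounded and pointwise centered. Also $\int z_y\dd\rho=0$. With $\Sigma=\sum_{y\ne y'}\epsilon_k^y\epsilon_k^{y'}$, we have
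\[
Z=1+O(\Sigma),\qquad\prod_y(1+z_y)-Z=\sum_yz_y+O(\Sigma).
\]
By Lemma \ref{l:gap},
\[
v_{k+1}=\tilde\E\Big[Z^{-1}\big\lVert\textstyle\prod_y(1+z_y)-Z\big\rVert^2\Big]\le\displaystyle\sum_y\tilde\E\norm{z_y}^2+Cv_k^{3/2}\le\frac{v_k}b+Cv_k^{3/2}.
\]
Thus $v_k$ decays geometrically. Then $\prod_k(1+Cb\sqrt{v_k})$ converges, and
\begin{equation}\label{eq:v}
v_k\le Cb^{-k}.
\end{equation}

For (i) we may assume $k\ge3$. Conditioning on depth $k$ multiplies the law of the first two levels by a density proportional to $\prod_zPY_{k-2}^z(\theta_{z'})$. Here $z$ runs over depth two and $z'$ is its parent. This density is $1+O(\sum_z\epsilon_{k-2}^z)$. So the conditional mean of $g$ is at most $C\norm g\sum_z\epsilon_{k-2}^z$ in absolute value. Fixing $\theta_{x'}$ changes the law of the half-tree by a bounded density, and \eqref{eq:v} gives the claim.

For (ii), conditioning on $\theta_{B_R^c}$ multiplies the law of $(\theta_o,\theta_y)$ by a density proportional to $Y^o_{R+1}(\theta_o)Y^y_R(\theta_y)$. The two factors refer to the two sides of the edge. As $g$ is orthogonal to functions of one variable,
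\[
|\E_{B_R^c}g|\le C\norm g\,\norm{Y_{R+1}^o-1}_{L^2(\rho)}\norm{Y_R^y-1}_{L^2(\rho)} .
\]
The joint law of the two sides has a bounded density with respect to the product of its marginals. So \eqref{eq:v} concludes the proof. \qed

\subsection{A tail estimate}
We claim that for all $\eta,p>0$,
\begin{equation}\label{eq:tail}
\mu(\epsilon_k^x>\eta)\le C(\eta,p)\,e^{-pk}.
\end{equation}
By \eqref{eq:v}, this holds for $p=\log b$ and all $\eta$. It is therefore enough to show that $p$ can be doubled.

By \eqref{eq:bp}, $PY_{k+l}^x$ is a Lipschitz function of the $PY_k^z$ with $z$ at depth $l$, with a constant depending only on $l$. If all of these but one equal $1$, then $PY_{k+l}^x=P^l(PY_k^z)$, which is within $Cb^{-l}$ of $1$. Given $\eta$, we can thus choose $l$, and then $\eta'$, such that $\epsilon^x_{k+l}>\eta$ forces $\epsilon_k^z>\eta'$ for at least two vertices $z$.

Given the spins at depth $l$, the $\epsilon_k^z$ are independent. Their conditional laws have bounded densities with respect to the unconditional ones. Hence
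\[
\mu(\epsilon_{k+l}^x>\eta)\le C(l)\,\mu(\epsilon_k^x>\eta')^2,
\]
which proves \eqref{eq:tail}.

\subsection{Proof of Lemma \ref{l:poinc}}
Erasing the edges at the top vertex of a finite tree changes the density by a bounded factor and makes the branches independent. By tensorization and induction, a tree of height $t\ge1$ has Poincar\'e constant at most $e^{Ct}$, for any boundary condition. This is the first assertion.

For the second we adapt the argument of Martinelli, Sinclair and Weitz \cite{MSW}. At the cost of a bounded factor, replace $\theta_o$ by $0$ in the interaction. It then suffices to treat the conditional law $\nu$ on one branch, whose levels are $|z|=1,\dots,R$. Norms now refer to $\nu$.

Let $g$ be smooth, and let $g_i$ be its martingale increment when level $i$ is revealed after the levels less than $i$. Thus $\Var_\nu g=\sum_i\norm{g_i}^2$. Let $A_i$ be the conditional expectation that resamples the levels $i,\dots,i+k-1$. Suppose that
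\begin{equation}\label{eq:vm}
\norm{A_ig_i}^2\le\frac1{4(k+1)}\norm{g_i}^2 .
\end{equation}
The function $A_ig_i$ depends on the levels up to $i+k$, and it is centered given the levels less than $i$. From $\norm{g_i}^2=\nu(g_i(g-A_ig))+\nu(g\,A_ig_i)$ we therefore get
\begin{equation}\label{eq:inc}
\norm{g_i}^2\le2\norm{g-A_ig}^2+\frac1{2(k+1)}\sum_{l=i}^{i+k}\norm{g_l}^2 .
\end{equation}
Since $A_i$ resamples independent blocks of bounded size,
\[
\norm{g-A_ig}^2\le C(k)\sum_{i\le|z|<i+k}\norm{\partial_zg}^2 .
\]

We now verify \eqref{eq:vm}. Given the levels less than $i$, the subtrees starting at level $i$ are independent. By tensorization, it suffices that in each of them the maximal correlation between the top spin and the spins at depth $k$ be at most $(4(k+1))^{-1/2}$. Under $\mu$, Lemma \ref{l:decay}(i) gives half of this bound for a large $k$, which we fix. Under $\nu$, the law of these $k+1$ levels is changed by a density $1+O(\sum_z\epsilon^z_{R+1-|z|})$, with $z$ at depth $k+1$. Such a change affects the maximal correlation by an amount of the same order. So there is $\eta>0$ such that \eqref{eq:vm} holds as soon as all these $\epsilon^z_{R+1-|z|}$ are at most $\eta$.

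Let $t=\lceil\varepsilon R\rceil$, with $R$ so large that $t>k$. By \eqref{eq:tail} and a union bound, \eqref{eq:vm} holds for all $i\le R-t$, except on a set of boundary conditions of probability at most $C(\varepsilon,p)e^{-pR}$. Outside this set, summing \eqref{eq:inc} gives
\[
\sum_{i\le R-t}\norm{g_i}^2\le C\sum_z\norm{\partial_zg}^2+\tfrac12\Var_\nu g .
\]
The sum over $i>R-t$ is the mean conditional variance over the last $t$ levels. By the first assertion, it is at most $e^{Ct}\sum_z\norm{\partial_zg}^2$. Hence $C_R\le Ce^{Ct}$, and it remains to take $\varepsilon$ small. \qed

\end{document}
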